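# The Optimal Size of a Linear Sketch for Adaptive Heavy Hitters and Sparse Recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** CountSketch recovers the $k$ heavy coordinates of a vector from $\tilde O(k)$ linear measurements, provided the vector is independent of the sketching matrix. Suppose instead that one matrix must serve $Q$ vectors, each chosen after seeing the previous answers. We show that $\tilde\Theta(k+\sqrt{kQ})$ measurements are necessary and sufficient. The best previous upper bound was $\tilde O(k\sqrt Q)$. In particular, a sketch of essentially the nonadaptive size withstands $k$ adaptive queries, and it can be made differentially private at the same time. The upper bound follows from an adaptive Johnson–Lindenstrauss theorem. Our decoder remembers earlier queries, and we prove that it must: for memoryless decoders the answer is $\tilde\Theta(k\sqrt Q)$.

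## 1. Introduction

Write $|x|$ for the Euclidean norm of $x$, and $\mathrm{tail}_k(x)$ for $x$ with its $k$ entries of largest magnitude set to zero. CountSketch [CCF04] uses $\tilde O(k)$ measurements to estimate every coordinate of $x$ within $|\mathrm{tail}_k(x)|/\sqrt k$. Pagh and Thorup [PT22] showed that it can be made differentially private at essentially no cost. They closed by asking whether the private sketch is also robust to adaptively chosen inputs. We answer the underlying question: how many measurements does any linear sketch need in order to give this guarantee on adaptive inputs?

**Model.** A *scheme* consists of a random matrix $S\in\mathbb R^{M\times d}$, drawn once, and a randomized decoder that knows $S$. In round $t=1,\dots,Q$, a computationally unbounded adversary who has seen $\hat x_1,\dots,\hat x_{t-1}$ chooses $x_t\in\mathbb R^d$ with $|x_t|\le1$. The decoder receives only $Sx_t$ and outputs $\hat x_t$. The goal is that, with probability at least $1-\delta$,

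$$\|\hat x_t-x_t\|_\infty\le |\mathrm{tail}_k(x_t)|/\sqrt k+\gamma\qquad\text{for all }t.\tag{1}$$

The precision $\gamma$ only fixes the dynamic range. The notation $\tilde O$ hides factors polylogarithmic in all parameters, including $1/\gamma$ and $1/\delta$.

A decoder is *memoryless* if it applies the same rule in every round, using only $S$, an initial random seed, $Sx_t$, and fresh coins.

### Previous results

- Hardt and Woodruff [HW13] showed that linear sketches for Euclidean norm estimation and $\ell_2/\ell_2$ recovery can be broken with polynomially many adaptive queries.
- The differential privacy method of Hassidim et al. [HKM+20] gives $\tilde O(k^{3/2}\sqrt Q)$ measurements for heavy hitters. Cohen, Lyu, Nelson, Sarlós, Shechner and Stemmer [CLN+22] improved this to $\tilde O(k\sqrt Q)$, which to our knowledge is the best previous bound. A matching attack on CountSketch itself appears in [CNSS23].
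- Cohen and Stemmer [CS26], following [ACS25], proved that $(1\pm\varepsilon)$ norm estimation needs $\tilde\Omega(\sqrt Q/\varepsilon)$ measurements.
- Gribelyuk et al. [GLL+26] showed that $\tilde O(1/\varepsilon^2+\sqrt Q/\varepsilon)$ samples suffice for $Q$ adaptive *scalar* statistical queries, and applied this to norm estimation. A heavy hitters query returns about $k$ numbers, each with accuracy $k^{-1/2}$. Charging for each number in their bound again gives $k\sqrt Q$.

### New results

**Theorem 1 (main theorem).** A Gaussian matrix with $M=\tilde O(k+\sqrt{kQ})$ rows, with a polynomial-time decoder, achieves (1). A memoryless decoder achieves (1) with $\tilde O(k\sqrt Q)$ rows.

Theorem 1 follows from a statement about arbitrary test vectors.

**Theorem 2 (adaptive Johnson–Lindenstrauss).** Let $u_1,\dots,u_n\in\mathbb R^d$ have norm at most 1 and be known to the decoder. A Gaussian matrix with $\tilde O(1/\varepsilon^2+\sqrt Q/\varepsilon)$ rows, with a polynomial-time decoder, guarantees with probability at least $1-\delta$ that

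$$|\langle u_j,\hat x_t\rangle-\langle u_j,x_t\rangle|\le\varepsilon\qquad\text{for all }j\le n,\ t\le Q.$$

A memoryless decoder achieves this with $\tilde O(\sqrt Q/\varepsilon^2)$ rows. Both decoders access $S$ only through the vectors $Su_j$ and $Sx_t$.

All $n$ inner products are released in every round, yet the dependence on $n$ is polylogarithmic.

Both bounds in Theorem 1 are optimal up to logarithmic factors. We prove this for two weaker guarantees:

$$\|\hat x_t-x_t\|_\infty\le |x_t|/\sqrt k+\gamma,\tag{2}$$

$$|\hat x_t-x_t|\le10\,|\mathrm{tail}_k(x_t)|+10\sqrt k\,\gamma.\tag{3}$$

Guarantee (3) is $\ell_2/\ell_2$ sparse recovery. It follows from (1) by keeping the $k$ largest entries of the estimate; see (9).

**Theorem 3 (lower bounds).** There are constants $c,k_0>0$ such that the following holds for $k_0\le k\le d$, $\gamma\le c/\sqrt{kQ}$ and $\delta\le1/100$.

(a) Every scheme achieving (2) or (3) has $M\ge c\min\{d,\ k+\sqrt{kQ}\}$.

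(b) Every memoryless scheme achieving (2) has $M\ge c\min\{d,\ k\sqrt Q\}$.

The attack in [CS26] works through a one-coordinate estimation task, so it essentially gives part (a) for (2), up to a logarithm. What is new in Theorem 3 is part (b), the case (3), and the removal of that logarithm.

**Corollary 4 (privacy).** Let $0<\sigma\le1$. Let $S$ have $M=\tilde O(k+\sqrt{kQ})$ rows and $N(0,1/M)$ entries. Suppose the decoder receives only $Sx_t+\nu_t$, with independent $\nu_t\sim N(0,4\sigma^2I)$. Then it can achieve (1) with additional error $\tilde O\big(\sigma(1+Q/k)^{1/4}\big)$.

With high probability every column of $S$ has norm at most 2. In that case each release is $\Delta^2/(2\sigma^2)$-zero-concentrated differentially private for inputs at $\ell_1$-distance $\Delta$ [BS16]. This is the guarantee obtained by adding $N(0,\sigma^2)$ noise to each coordinate of $x_t$. So for $Q\le k$ we match the size and error of Private CountSketch up to logarithms, against adaptive inputs.

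**Scope.** We count measurements, in exact real arithmetic. The matrix is dense and the decoder uses polynomial memory, so Theorem 1 is not a streaming space bound. We have not optimized the logarithms.

### Outline

We first split each query as $x_t=z_t+Xc_t$ (Section 5). The residuals $z_t$ do not accumulate in any direction. The matrix $X$ has only $\tilde O(k)$ columns, and the coefficients $c_t$ can safely be made public.

Each of the two parts is then answered by a cascade of independent sketches (Section 4). In the cascade, a public linear predictor learns the *difference* between consecutive sketches. A sketch leaks information only when an adjacent predictor is corrected, and corrections beyond the first level are needed only to the extent that information has leaked. Hence corrections decay geometrically along the cascade, and the last sketch remains almost independent of the queries.

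A hierarchy in which corrections become rarer is the estimator–corrector–learner idea used in [GLL+26]. Paying only for failed checks is the sparse vector technique, as in [HR10]. Our splitting step is related to uniform row sampling [CLM+15]. The new ingredients are the splitting itself, the public predictors, a causal clipping map (Section 3), and a transport argument that replaces privacy of the rows of $S$.

## 2. Conventions and tools

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. Inner products and Lipschitz constants for matrices refer to the latter. The letter $C$ denotes absolute constants.

Put $\lambda=C_0\log(2dnQ/(\varepsilon\delta))$ for a large constant $C_0$. *Whp* means outside an event of probability $(\lambda dnQ/(\varepsilon\delta))^{O(1)}e^{-\lambda}$, where the exponent does not depend on $C_0$. A *block* is an $m\times d$ matrix with independent $N(0,1/m)$ entries. We always have $C\lambda\le m\le(\lambda Q/\varepsilon)^{O(1)}$.

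Our decoder consists of components with independent randomness. To analyze one, we regard the adversary together with all other components as its adversary, and we fix their randomness. If the component requires a promise about its input, we stop that adversary just before the first violation. Failure probabilities then add.

We use the following standard facts about a block $A$ and fixed inputs [Ver18].

- **(G1)** If $|u|,|x|\le1$, then whp $|\langle Au,Ax\rangle-\langle u,x\rangle|\le C\sqrt{\lambda/m}$.
- **(G2)** Whp $\|AW\|_F\le2\|W\|_F$ and $\|AZ\|\le2\|Z\|+\|Z\|_F/\sqrt m$.
- **(G3)** If $m\ge Ch\lambda$, then whp $|Aw|\le2|w|$ for every $w$ in the span of any $h$ of the $u_j$.

We also use two inequalities.

**(M) Matrix Freedman** [Tro11]. Let $M_t=\sum_{s\le t}D_s$ be a $d_1\times d_2$ matrix martingale, with variation

$$V_t=\max\Big\{\Big\|\sum_{s\le t}\mathbb E_{s-1}D_sD_s^\top\Big\|,\ \Big\|\sum_{s\le t}\mathbb E_{s-1}D_s^\top D_s\Big\|\Big\}.$$

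If $\|D_s\|\le b$ for all $s$, then

$$\Pr[\exists t:\ \|M_t\|\ge a,\ V_t\le v]\le(d_1+d_2)\exp\Big(-\frac{a^2}{2v+2ab/3}\Big).$$

If instead each $D_s$ is conditionally Gaussian, the same bound holds with $b=0$. This follows from the master tail bound in [Tro11], since $\mathbb E e^{gH}=e^{H^2/2}$ for symmetric $H$ and $g\sim N(0,1)$.

**(T) Transport.** Suppose $A$ has density $p$ with respect to the law of a block, and $\log p$ is Lipschitz. Then $A$ can be coupled with a block $A'$ so that

$$\mathbb E\|A-A'\|_F^2\le m^{-2}\,\mathbb E\|\nabla\log p(A)\|_F^2.$$

This is Talagrand's inequality [Tal96] followed by the Gaussian logarithmic Sobolev inequality [Gro75].

## 3. Clipping a matrix whose columns arrive online

Call a map on matrices *causal* if column $t$ of its output depends only on the first $t$ columns of its input.

**Lemma 5.** Let $\Lambda=6\lambda^2$. There is a causal, $\Lambda$-Lipschitz, polynomial-time map $\mathcal C$ on matrices with at most $Q$ columns such that $\|\mathcal C(Y)\|\le\Lambda$ for all $Y$, and $\|\mathcal C(Y)-Y\|\le6\cdot2^{-\lambda}$ whenever $\|Y\|\le3$.

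*Proof.* Let $Y_t$ be $Y$ with the columns after $t$ set to zero. Define

$$H_t=(I+Y_tY_t^\top)^{-1},\qquad v_t=(I+Y_t^\top Y_t)^{-1}e_t,\qquad r_t=H_tYe_t=Yv_t .$$

The vector $v_t$ is supported on the first $t$ coordinates, and $e_t-v_t=Y_t^\top r_t$. Let $V$ have columns $v_t$, and let $\mathcal R(Y)=YV$, which has columns $r_t$. The map $\mathcal R$ is causal.

For $s\le t$ we have $v_s^\top(I+Y^\top Y)v_t=v_s^\top e_t$. This is zero for $s<t$ and at most 1 for $s=t$. Hence $V^\top(I+Y^\top Y)V\preceq I$, which gives $\|V\|\le1$ and $\|\mathcal R(Y)\|\le1$.

Differentiating $r_t$ in a direction $\dot Y$ gives

$$\dot r_t=H_t\dot Yv_t-H_tY_t\dot Y_t^\top r_t .$$

We have $\|H_t\|\le1$, $\|H_tY_t\|\le\frac12$ and $|\dot Y_t^\top r_t|\le|\dot Y^\top r_t|$. Therefore

$$\|\dot{\mathcal R}\|_F\le\|\dot YV\|_F+\tfrac12\|\dot Y^\top\mathcal R(Y)\|_F\le\tfrac32\|\dot Y\|_F .$$

So $\mathcal E(Y)=Y-\mathcal R(Y)=Y(I-V)$ is causal and $\frac52$-Lipschitz.

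The matrix $I-V$ is the upper triangular part of $Y^\top\mathcal R(Y)$. Taking this part increases the operator norm by a factor of at most $1+\lceil\log_2Q\rceil\le\lambda$. To see this, split the triangle into the diagonal and dyadic levels, each level consisting of submatrices with disjoint rows and disjoint columns. Thus $\|\mathcal E(Y)\|\le\lambda\|Y\|^2$, and the $q$-fold iterate satisfies

$$\lambda\|\mathcal E^q(Y)\|\le(\lambda\|Y\|)^{2^q}.$$

Take $q=\lceil\log_2\lambda\rceil$ and $a=6\lambda$, and set

$$\mathcal C(Y)=Y-a\,\mathcal E^q(Y/a)=a\sum_{i<q}\mathcal R\big(\mathcal E^i(Y/a)\big).$$

The second expression gives $\|\mathcal C(Y)\|\le aq\le\Lambda$. The first gives Lipschitz constant at most $1+(5/2)^q\le\Lambda$, and error at most $6\cdot2^{-\lambda}$ when $\|Y\|\le3$. ∎

## 4. The cascade

Consider the following game with a parameter $R\ge1$. In each of $Q$ rounds, the adversary may append one column to a matrix $Z$ with $d$ rows. It then announces a vector $\phi_t$, indexed by the current columns, with $|\phi_t|\le1$. The decoder sees $\phi_t$ and the sketches of the columns. It must estimate every $\langle u_j,Z\phi_t\rangle$. We pad vectors and matrices with zeros as $Z$ grows.

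The adversary promises that $\|Z\|^2\le R$ and $\|Z\|_F^2\le mR$, and that one of two cases, fixed in advance, applies:

- **(I)** A column of norm at most 1 is appended in every round, and $\phi_t=e_t$.
- **(II)** $R=1$.

In both cases $|Z\phi_t|\le1$ and $\|Z\|_F^2\le Q$.

**Proposition 6.** If $m\ge C\lambda^7\sqrt R/\varepsilon^2$, then a polynomial-time decoder using at most $\lambda$ blocks outputs vectors $\hat x_t$ such that, with probability at least $1-\delta$, $|\langle u_j,\hat x_t-Z\phi_t\rangle|\le\varepsilon$ for all $j$ and $t$.

### The decoder

Put $\tau=\varepsilon/(4\lambda)$ and $L=\lceil\log_2(30Q/(\tau^2\delta))\rceil\le\lambda$. Let $A_1,\dots,A_L$ be independent blocks, and let $A_0=0$.

Let $\Pi$ be the Euclidean projection onto the ball of radius 2. In case (I), let $\mathcal C$ apply $\Pi$ to each column. In case (II), let $\mathcal C$ be the map of Lemma 5. Define

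$$f_{t,j}(A)=\big\langle\Pi(Au_j),\ \mathcal C(AZ)\phi_t\big\rangle .$$

This function is $3\Lambda$-Lipschitz in $A$. By causality, it does not change when later columns are appended to $Z$.

The decoder keeps matrices $W_0,\dots,W_{L-1}$ of the same shape as $Z$, initially zero. In round $t$, a *test* is a triple $(\ell,j,s)$ with $0\le\ell<L$, $j\le n$ and $s=\pm1$. It computes

$$\theta=s\big(f_{t,j}(A_{\ell+1})-f_{t,j}(A_\ell)-\langle u_j,W_\ell\phi_t\rangle\big)$$

and *fires* with probability $\pi=\big(1+e^{-\lambda(\theta-2\tau)/\tau}\big)^{-1}$. Round $t$ proceeds as follows.

1. Run all tests in a fixed order.
2. If a test $(\ell,j,s)$ fires, set $W_\ell\leftarrow W_\ell+\tau s\,u_j\phi_t^\top$ and return to step 1.
3. After a complete pass with no firing, output $\hat x_t=\sum_\ell W_\ell\phi_t$.

The decoder aborts if the total number of firings reaches $2^L$. So it runs at most $2nL(Q+2^L)$ tests.

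### Proof of Proposition 6

We may assume the adversary is deterministic. Let $T$ be the sequence of all test outcomes. It takes finitely many values, and it determines $Z$, the $\phi_t$ and the $W_\ell$. Let $N_\ell$ count the firings at level $\ell$. Put $n_\ell=\mathbb EN_\ell$ and $n_{-1}=n_L=0$.

**Step 1: few firings imply little dependence.** Fix $1\le\ell\le L$. Let $p_h(A_1,\dots,A_L)$ be the probability that $T=h$, given the blocks. Index the tests by $i$, and let $b_i\in\{0,1\}$ be their outcomes. For almost every value of the blocks,

$$\nabla_{A_\ell}\log p_T=\frac\lambda\tau\sum_i(b_i-\pi_i)\nabla_{A_\ell}\theta_i .$$

Given the blocks, the summands are martingale differences. The gradient $\nabla_{A_\ell}\theta_i$ has norm at most $3\Lambda$, and it vanishes unless test $i$ has level $\ell-1$ or $\ell$. The conditional variance of $b_i$ is at most its conditional mean $\pi_i$. Hence

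$$\mathbb E\|\nabla_{A_\ell}\log p_T\|_F^2\le(3\Lambda\lambda/\tau)^2(n_{\ell-1}+n_\ell).$$

Let $\bar p_h(A_\ell)$ be the average of $p_h$ over the other blocks. Given $T=h$, the density of $A_\ell$ with respect to the law of a block is proportional to $\bar p_h$. Moreover,

$$\nabla\log\bar p_h=\mathbb E[\nabla_{A_\ell}\log p_h\mid A_\ell,\ T=h].$$

Apply (T) for each $h$, followed by Jensen's inequality. We obtain a block $A'_\ell$, *independent of $T$*, such that $\Delta_\ell=\|A_\ell-A'_\ell\|_F$ satisfies

$$\mathbb E\Delta_\ell^2\le\Big(\frac{3\Lambda\lambda}{m\tau}\Big)^2(n_{\ell-1}+n_\ell).\tag{4}$$

Put $\Delta_0=0$.

**Step 2: a good event.** Let $\mathcal G$ be the event that the following hold for all $1\le\ell\le L$.

(i) Every test that fires has $\theta\ge\tau$, and every other test has $\theta\le3\tau$.

(ii) $|A_\ell w|\le2|w|$ on the span of any $h_0=\lfloor64/\tau^2\rfloor+1$ of the $u_j$.

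(iii) $\|A'_\ell Z\|\le3\sqrt R$, and $\|A'_\ell W_i\|_F\le2\|W_i\|_F$ for each final matrix $W_i$.

(iv) For all $t,j$ we have $|A'_\ell u_j|\le2$, $|A'_\ell Z\phi_t|\le2$, and $|f_{t,j}(A'_\ell)-\langle u_j,Z\phi_t\rangle|\le\tau/8$.

Each test violates (i) with probability at most $e^{-\lambda}$. Property (ii) is (G3). Since $A'_\ell$ is independent of $T$, properties (iii) and (iv) hold whp by (G1), (G2) and Lemma 5. For large $C_0$ we therefore have $\Pr[\mathcal G^c]\le4^{-L}\le\delta/3$.

**Step 3: little dependence implies few firings.** Work on $\mathcal G$. Fix $0\le\ell<L$, and let $W$ be the final value of $W_\ell$. Define

$$\Phi(A)=\langle AW,\ \mathcal C(AZ)\rangle.$$

If $A$ is any $A_i$ or $A'_i$, then $\Pi(Au_j)=Au_j$ for all $j$. For such $A$, the quantity $\Phi(A)$ is the sum of $\tau sf_{t,j}(A)$ over the firings at level $\ell$.

By (i), each such firing increases $\|W_\ell\|_F^2$ by at most

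$$2\tau s\langle u_j,W_\ell\phi_t\rangle+\tau^2\le2\tau s\big(f_{t,j}(A_{\ell+1})-f_{t,j}(A_\ell)\big)-\tau^2 .$$

Summing gives

$$\|W\|_F^2+\tau^2N_\ell\le2\big(\Phi(A_{\ell+1})-\Phi(A_\ell)\big).\tag{5}$$

For $i\ge1$, property (iv) gives

$$|\Phi(A'_i)-\langle W,Z\rangle|\le\tau^2N_\ell/8.\tag{6}$$

We claim that also

$$|\Phi(A_i)-\Phi(A'_i)|\le3\Lambda\sqrt R\,\|W\|_F\,\Delta_i.\tag{7}$$

To prove this, write $A=A_i$, $A'=A'_i$, $Y=\mathcal C(AZ)$ and $Y'=\mathcal C(A'Z)$.

*Case (II).* The difference in (7) equals

$$\langle(A-A')W,Y\rangle+\langle A'W,Y-Y'\rangle .$$

The first term is at most $\Delta_i\|W\|_F\|Y\|\le\Lambda\Delta_i\|W\|_F$ in absolute value. The second is at most $2\|W\|_F\cdot\Lambda\Delta_i$, by (iii) and Lemma 5.

*Case (I).* We first show that each column of $W$ receives fewer than $h_0$ updates. Otherwise, let $w$ be such a column just after its $h_0$-th update. Apply the calculation behind (5) to these updates alone. Property (ii) and the clipping to radius 2 give $|w|^2+\tau^2h_0\le16|w|$. Hence $\tau^2h_0\le64$, a contradiction.

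It now follows from (ii) that $\|AW\|_F\le2\|W\|_F$. Also $Y'=A'Z$ by (iv). The difference in (7) equals

$$\langle(A-A')W,Y'\rangle+\langle AW,Y-Y'\rangle,$$

whose absolute value is at most $(3\sqrt R+2\sqrt R)\|W\|_F\Delta_i$. This proves (7).

For $\ell\ge1$, inequalities (5)–(7) give

$$\|W\|_F^2+\tau^2N_\ell/2\le6\Lambda\sqrt R\,\|W\|_F(\Delta_\ell+\Delta_{\ell+1}).$$

For $\ell=0$ we have $\Phi(A_0)=0$ and $\langle W,Z\rangle\le\sqrt Q\,\|W\|_F$, so

$$\|W\|_F^2+\tau^2N_0/2\le2\|W\|_F\big(\sqrt Q+3\Lambda\sqrt R\,\Delta_1\big).$$

Completing the square in $\|W\|_F$ gives, in both cases,

$$\tau^2N_\ell\le36\Lambda^2R\,(\Delta_\ell^2+\Delta_{\ell+1}^2)+4Q\cdot\mathbf 1_{\ell=0}.\tag{8}$$

**Step 4: geometric decay.** The hypothesis on $m$ ensures that

$$\kappa:=\frac{324\,\Lambda^4\lambda^2R}{m^2\tau^4}\le\frac19 .$$

Take expectations in (8) and apply (4). Since $N_\ell\le2^L$ always, the event $\mathcal G^c$ contributes at most $2^{-L}$. Thus

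$$n_\ell\le\kappa(n_{\ell-1}+2n_\ell+n_{\ell+1})+4Q\tau^{-2}\mathbf 1_{\ell=0}+2^{-L}.$$

Multiply by $2^\ell$ and sum over $\ell$. The terms containing $\kappa$ contribute at most $\frac92\kappa\sum_\ell2^\ell n_\ell\le\frac12\sum_\ell2^\ell n_\ell$. Therefore

$$\sum_\ell2^\ell n_\ell\le10Q/\tau^2 .$$

By Markov's inequality, the decoder aborts with probability at most $\delta/3$. We also get $n_{L-1}\le\delta$, so (4) gives

$$\Pr[3\Lambda\Delta_L>\tau/2]\le\kappa\,n_{L-1}\le\delta/3.$$

Suppose that $\mathcal G$ holds and neither of these two events occurs. By (iv) and the Lipschitz bound, $f_{t,j}(A_L)$ is within $\tau$ of $\langle u_j,Z\phi_t\rangle$. In the last pass of round $t$, property (i) gives

$$|f_{t,j}(A_{\ell+1})-f_{t,j}(A_\ell)-\langle u_j,W_\ell\phi_t\rangle|\le3\tau\qquad\text{for all }\ell,j.$$

Summing over $\ell$ shows that $\langle u_j,\hat x_t\rangle$ is within $3L\tau$ of $f_{t,j}(A_L)$. The total error is at most $(3L+1)\tau\le\varepsilon$. ∎

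## 5. Splitting the queries

We first show that a block still preserves norms after many noisy sketches have been published.

**Lemma 7.** Let $B$ be a block. An observer adaptively chooses $x_1,\dots,x_Q$ of norm at most 1 and sees $b_t=Bx_t+g_t$. The noise vectors $g_t\sim N(0,\sigma_t^2I/m)$ are independent, and the $\sigma_t\ge0$ are fixed in advance. Suppose that

$$r\ge\max\Big\{1,\ \sum_t\min(1,\sigma_t^{-2})\Big\}\qquad\text{and}\qquad m\ge C\lambda^2r.$$

Then any one vector $w$ determined by the observations satisfies $|w|/2\le|Bw|\le2|w|$ whp.

*Proof.* Given the first $t$ observations, $B$ is Gaussian with some mean $\hat B_t$. Its rows are independent, with a common covariance $\Sigma_t/m$. Starting from $\hat B_0=0$ and $\Sigma_0=I$, Gaussian conditioning gives

$$v_t=\frac{\Sigma_{t-1}x_t}{\sqrt{x_t^\top\Sigma_{t-1}x_t+\sigma_t^2}},\qquad\hat B_t=\hat B_{t-1}+h_tv_t^\top,\qquad\Sigma_t=\Sigma_{t-1}-v_tv_t^\top,$$

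where $h_t\sim N(0,I/m)$ conditionally on the past. If the denominator vanishes, take $v_t=0$. It follows that $\sum_tv_tv_t^\top\preceq I$ and $\sum_t|v_t|^2\le r$.

Viewed as a vector, $\hat B_t$ is a martingale with variation at most $r$. By (M), whp $\|\hat B_t\|_F^2\le4\lambda r$ for all $t$. Also, whp $\big||h_t|^2-1\big|\le1/8$ for all $t$.

Let $H_t=\hat B_t^\top\hat B_t+\Sigma_t$. Then

$$H_t-I=M_t+M_t^\top+\sum_{s\le t}(|h_s|^2-1)v_sv_s^\top,\qquad M_t=\sum_{s\le t}\hat B_{s-1}^\top h_sv_s^\top .$$

Suppose the two events above hold, and let $t$ be the first time that $\|H_t-I\|>1/4$. Then $\|M_t\|\ge1/16$. For $s\le t$ we have $\|\hat B_{s-1}\|^2\le5/4$, so the variation of $M_t$ is at most $\max\{5r/(4m),\,4\lambda r/m\}$. By (M) and $m\ge C\lambda^2r$, whp no such $t$ exists.

Finally, given all observations, $Bw$ is Gaussian with covariance at most $|w|^2I/m$. Its conditional second moment is $w^\top H_Qw$, which lies between $\frac34|w|^2$ and $\frac54|w|^2$. Gaussian concentration of $|Bw|$ completes the proof. ∎

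**Proposition 8.** Let $1\le K\le Q$ and $m\ge C\lambda^3\sqrt{KQ}$. Using one block $B$, a decoder can compute coefficient vectors $c_t$ online, and can maintain a matrix $X$ that gains at most one column per round, with the following properties. Each column of $X$ is a linear combination of the queries so far, with coefficients known to the decoder. Whp, with $z_t=x_t-Xc_t$:

1. $X$ has at most $C\lambda K$ columns, and $\|X\|\le2$.
2. $|c_t|,|z_t|\le C\sqrt\lambda$ for all $t$.
3. The matrix $Z=[z_1,\dots,z_Q]$ satisfies $\|Z\|\le C\lambda\sqrt{Q/K}$.

*Proof.* We maintain the invariant that $O=BX$ has orthonormal columns. Let $P_t=OO^\top$ at the start of round $t$, and let $f_t=(I-P_t)Bx_t$. After $x_t$ is chosen, toss a coin $\xi_t$ that equals 1 with probability $p=K/Q$.

- If $\xi_t=1$, set $g_t=0$. If also $f_t\ne0$, append $(x_t-XO^\top Bx_t)/|f_t|$ to $X$. This appends $f_t/|f_t|$ to $O$.
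- If $\xi_t=0$, draw $g_t\sim N(0,I/K)$.

Then set $c_t=O^\top(Bx_t+g_t)$, using the updated $O$. This gives

$$Bz_t=(1-\xi_t)f_t-P_tg_t .$$

Whp $\sum_t\xi_t\le C\lambda K$. Condition on such a sequence of coins. The vectors $x_t,z_t$ and the matrix $X$ are then determined by the observations $Bx_t+g_t$. So Lemma 7 applies with $r=C\lambda K+QK/m$. Apply it to every $x_t$, every $z_t$, and top left singular vectors of $X$ and $Z$. Whp,

$$|Bx_t|\le2,\qquad|z_t|\le2|Bz_t|,\qquad\|X\|\le2\|BX\|\le2,\qquad\|Z\|\le2\|BZ\|.$$

Since $P_t$ has rank at most $C\lambda K$, whp $|P_tg_t|\le C\sqrt\lambda$. This proves items 1 and 2.

It remains to bound $\|BZ\|$. We now condition on $B$ instead of on the coins. Replace $f_t$ by zero whenever $|f_t|>2$; whp this changes nothing.

The vectors $f_t$ with $\xi_t=1$ are mutually orthogonal, so $\sum_t\xi_tf_tf_t^\top\preceq4I$. Let $F_t=p\sum_{s\le t}f_sf_s^\top$. The martingale $\sum_{s\le t}(p-\xi_s)f_sf_s^\top$ has increments of norm at most 4, variation at most $4\|F_t\|$, and norm at least $\|F_t\|-4$. Apply (M) at the first time that $\|F_t\|$ exceeds $C\lambda$. Whp there is no such time, so

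$$\|[f_1,\dots,f_Q]\|^2\le C\lambda Q/K.$$

The martingale $\sum_tP_tg_te_t^\top$ has conditionally Gaussian increments, once $\xi_t$ is revealed. Its variation is at most $\max\{Q/K,\ \max_t\operatorname{rank}(P_t)/K\}$, which whp is at most $C\lambda Q/K$. By (M), whp its norm is at most $C\lambda\sqrt{Q/K}$. Adding the two bounds proves item 3. ∎

## 6. Proofs of the upper bounds

### Proof of Theorem 2

Let $K=\lceil\varepsilon^{-2}\rceil$. By increasing $Q$ we may assume $Q\ge K$. Use Proposition 8 to write $x_t=z_t+Xc_t$. By linearity, the decoder can compute the sketches of $z_t$ and of the columns of $X$ under every other block.

Run two independent cascades, each with accuracy $\varepsilon/(C\sqrt\lambda)$ and failure probability $\delta/3$:

- case (I), on the columns $z_t/(C\sqrt\lambda)$, with $R=C\lambda Q/K$;
- case (II), on the matrix $X/2$, with $\phi_t=c_t/(C\sqrt\lambda)$.

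Proposition 8 supplies the operator norm promises. The Frobenius promises hold because $Q\le mR$ in the first cascade and $C\lambda K\le m$ in the second. Rescale the two outputs and add them.

The first cascade needs $m=\tilde O(K\sqrt{Q/K})$, the second needs $m=\tilde O(K)$, and the splitting needs $m=\tilde O(\sqrt{KQ})$. There are $O(\lambda)$ blocks, so the total is $\tilde O(\sqrt{KQ})$ rows.

For the memoryless version, apply case (I) directly to the columns $x_t$, with $R=Q$. Round $t$ uses only column $t$ of each $W_\ell$, which starts at zero. The abort counter is the only remaining state. It can be omitted, since it has no effect on a successful run. ∎

### Proof of Theorem 1

We need a coarse norm test. It must answer "small" if $|w|\le\rho/4$ and "large" if $|w|>\rho/2$. For a standard Gaussian row $a$, the probability that $|\langle a,w\rangle|>\rho/4$ is at most $0.32$ in the first case and at least $0.61$ in the second.

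By [BNS+16], given $\tilde O(\sqrt{Q'})$ independent samples, empirical means with suitable independent Gaussian noise estimate $Q'$ adaptively chosen probabilities to within $0.1$, with probability $1-\delta$. So $\tilde O(\sqrt Q)$ further Gaussian rows implement $\tilde O(Q)$ norm tests, without memory.

Let $H_k(v)=v-\mathrm{tail}_k(v)$. If $\|v-x\|_\infty\le\beta$, then

$$|x-H_k(v)|\le|\mathrm{tail}_k(x)|+3\sqrt k\,\beta.\tag{9}$$

Indeed, let $J$ and $J^*$ index the $k$ largest entries of $v$ and $x$. Then $|(x-v)_J|\le\sqrt k\beta$ and $|x_{J^*\setminus J}|\le|x_{J\setminus J^*}|+2\sqrt k\beta$, which together give (9).

Use Theorem 2 with $u_j=e_j$, $\varepsilon=1/(24\sqrt k)$, and $Q\lceil\log_2(1/\gamma)\rceil$ queries. To answer a query $x$, start with $\tilde x=0$ and $\rho=1$. Repeat the following steps, which maintain $|x-\tilde x|\le\rho$.

1. If $\rho\le\gamma$, output $\tilde x$.
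2. Submit $(x-\tilde x)/\rho$ to the decoder of Theorem 2. This yields $v$ with $\|v-x\|_\infty\le\varepsilon\rho$.
3. Apply the norm test to $x-H_k(v)$. If it answers "large", output $v$. Otherwise set $\tilde x\leftarrow H_k(v)$ and $\rho\leftarrow\rho/2$.

An output in step 1 has error at most $\gamma$. If the test answers "large", then (9) gives $|\mathrm{tail}_k(x)|\ge\rho/4-\rho/8$. Hence $\|v-x\|_\infty\le\varepsilon\rho\le|\mathrm{tail}_k(x)|/\sqrt k$.

This procedure keeps no state of its own between queries, so both statements of the theorem follow. ∎

### Proof of Corollary 4

The proof of Theorem 1 is unchanged if the queries have extra coordinates that are never estimated and are counted in the tail. The decoder never reads the corresponding columns of the matrix.

Adjoin the columns $\nu_t/(2\sigma\sqrt M)$ to $S$. The enlarged matrix again has independent $N(0,1/M)$ entries, and $Sx_t+\nu_t$ is its sketch of $x_t+2\sigma\sqrt M\,e_{d+t}$. These vectors have norm at most $3\sqrt M$, so rescaling them affects only logarithmic factors. The tail grows by at most $2\sigma\sqrt M$. The additional error is therefore $2\sigma\sqrt{M/k}=\tilde O\big(\sigma(1+Q/k)^{1/4}\big)$. ∎

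## 7. Proofs of the lower bounds

As in [ACS25, CS26], both attacks correlate the answers with Gaussian noise placed in the queries. Let $P$ be the orthogonal projection onto the row space of $S$. In this section we number rounds from 0.

All queries will satisfy $\mathbb E|x_t|^2\le11$. The actual adversary divides them by $110\sqrt Q$, rescales the answers, and stops if a query leaves the unit ball. It stops with probability less than $0.001$. We may therefore analyze the unscaled process without stopping. Each answer is then wrong with probability at most $0.011$, and the precision term is at most $110c/\sqrt k$.

### Part (a)

Put $r=\lfloor k/10^7\rfloor$ and $\theta=10^{-8}$. We may assume $M\le\theta d$. Set $\sigma^2=\theta/d$ and $\eta=\theta\sigma r/M$.

Let $Z_0\in\mathbb R^{d\times r}$ have as its columns $r$ distinct, uniformly random coordinate vectors. In round $t$, draw $w\sim N(0,I_r/r)$ and $g\sim N(0,I_d)$, and query

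$$x_t=Z_tw+\sigma g .$$

Let $\hat w=Z_0^\top\hat x_t$ and $b=\hat w/|\hat w|$, taking any unit vector if $\hat w=0$. Update

$$Z_{t+1}=Z_t-\eta\,gb^\top .$$

The potential $\Psi_t=\mathbb E\|PZ_t\|_F^2$ satisfies $\Psi_0\le rM/d$. We prove by induction that every round decreases it by at least $\eta\sigma r/4$. Suppose the first $t$ rounds do. Since $\Psi_t\ge0$,

$$t\le\frac{4M}{d\eta\sigma}=\frac{4M^2}{\theta^2r}.\tag{10}$$

*The query is nearly sparse.* In each round, $(I-P)g$ is independent of $b$ given $S$ and the past. So $(I-P)Z_t$ is a martingale, and

$$\mathbb E\|(I-P)(Z_t-Z_0)\|_F^2\le t\eta^2d\le4\theta r.$$

Also $\mathbb E\|P(Z_t-Z_0)\|_F^2\le4\Psi_0\le4\theta r$. Hence $\mathbb E|x_t-Z_0w|^2\le9\theta$.

*The answer is correlated with $w$.* With probability at least $0.98$, the answer is correct, $|w|\le100$, and $|x_t-Z_0w|\le1/200$. On this event, either (2) or (3) gives $|\hat w-w|\le0.1$ for small $c$, and so $\langle w,b\rangle\ge|w|-0.2$. We have $\mathbb E|w|\ge\sqrt{2/\pi}$ and $\mathbb E|w|^2=1$. By Cauchy–Schwarz,

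$$\mathbb E\langle w,b\rangle\ge\sqrt{2/\pi}-0.2-2\sqrt{0.02}>\tfrac14.\tag{11}$$

*The answer is therefore correlated with $g$.* Given $S$ and the past, the vectors $Z_t^\top Pg-\sigma rw$ and $Px_t$ are centered and jointly Gaussian. Their cross-covariance is $\sigma Z_t^\top P-\sigma Z_t^\top P=0$, so they are independent. The answer depends on $(w,g)$ only through $Px_t$. Hence

$$\mathbb E\langle Z_t^\top Pg,b\rangle=\sigma r\,\mathbb E\langle w,b\rangle\ge\sigma r/4.\tag{12}$$

It follows that

$$\Psi_{t+1}\le\Psi_t-\eta\sigma r/2+\eta^2M\le\Psi_t-\eta\sigma r/4,$$

which completes the induction.

Taking $t=Q$ in (10) gives $M\ge\theta\sqrt{rQ}/2$. Taking $t=0$ in (12) gives $\sigma r/4\le\sqrt{\Psi_0}$, so $M\ge\theta r/16$. ∎

### Part (b)

We may assume $M\le d/2000$. Put

$$N=\min\{Q,d^2\},\qquad\eta^2=\frac1{dN},\qquad\sigma_t^2=(2N-t)\eta^2,\qquad s=\frac{1020}{\sqrt k}\le1.$$

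Choose a coordinate $j$ uniformly at random, and set $z_0=0$. In round $t<N$, draw $w\sim N(0,s^2)$ and a standard Gaussian vector $g$ on the coordinates other than $j$. Query

$$x_t=z_t+we_j+\sigma_tg.$$

Let $a\in\{\pm1\}$ be the sign of coordinate $j$ of the answer, and set $z_{t+1}=z_t+\eta ag$.

Write $\mathbb E_t$ for expectation given $S$, the decoder's seed, $j$, and the past. Let $v_t=\mathbb E_t[ag]$ and $\alpha_t=\mathbb E_t[aw]/s$.

*An upper bound on the $v_t$.* Since the decoder is memoryless, the expected value of $a$ on a query $x$ is a function $f(x)\in[-1,1]$ that does not depend on $t$. Define

$$h_t(g)=\mathbb E_wf(z_t+we_j+\sigma_tg),\qquad\Phi_t=\mathbb E_gh_t(g).$$

Let $\rho=\eta/\sigma_t\ge1/\sqrt{2N}$, and let $U_\rho$ be the Gaussian noise operator. Because $\sigma_{t+1}^2=\sigma_t^2-\eta^2$, we have $\Phi_{t+1}=(U_\rho h_t)(ag)$.

Let $h_t^{(i)}$ be the degree-$i$ Hermite component of $h_t$. Split $U_\rho h_t$ into its even and odd parts, and use $\mathbb E_t[a\mid g]=h_t(g)$. This gives

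$$\mathbb E_t\Phi_{t+1}=\Phi_t+\sum_{i\text{ odd}}\rho^i\|h_t^{(i)}\|_{L^2}^2\ge\Phi_t+\rho|v_t|^2 .$$

Since $|\Phi_t|\le1$, it follows that

$$\sum_{t<N}\mathbb E|v_t|^2\le3\sqrt N.\tag{13}$$

Splitting $z_t$ into its martingale part and its drift now gives

$$\mathbb E|z_t|^2\le2\eta^2Nd+2\eta^2N\cdot3\sqrt N\le8.$$

Hence $\mathbb E|x_t|^2\le11$.

*A lower bound on the $v_t$.* Let $\mathcal J$ be the event $P_{jj}\le1000M/d$, which has probability at least $0.999$. With probability at least $0.98$, the event $\mathcal J$ holds, $|x_t|\le100$, and the answer is correct. Coordinate $j$ of $x_t$, which equals $w$, is then estimated within $s/10$. As in (11), we get $\mathbb E[\mathbf 1_{\mathcal J}\alpha_t]\ge1/4$.

The vector $y=we_j/s^2+g/\sigma_t$ has conditional cross-covariance $I$ with $x_t$. Hence $(I-P)y$ is conditionally independent of $Px_t$, and so of $a$. It follows that

$$\mathbb E_t[ay]=(\alpha_t/s)e_j+v_t/\sigma_t$$

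lies in the row space of $S$. Every vector $q$ in the row space satisfies $q_j^2\le P_{jj}|q|^2$. On $\mathcal J$ we have $P_{jj}\le1/2$, and always $\sigma_t^2\ge1/d$. So on $\mathcal J$,

$$\alpha_t^2\le2P_{jj}\,s^2|v_t|^2/\sigma_t^2\le2000\,Ms^2|v_t|^2 .$$

Thus $\mathbb E|v_t|^2=\Omega(k/M)$ for every $t<N$. By (13), $M=\Omega(k\sqrt N)$, which proves the claim. ∎

## References

[ACS25] S. Ahmadian, E. Cohen, U. Stemmer. The cost of compression: tight quadratic black-box attacks on sketches for $\ell_2$ norm estimation. arXiv:2507.16345, 2025.

[BNS+16] R. Bassily, K. Nissim, A. Smith, T. Steinke, U. Stemmer, J. Ullman. Algorithmic stability for adaptive data analysis. STOC 2016.

[BS16] M. Bun, T. Steinke. Concentrated differential privacy: simplifications, extensions, and lower bounds. TCC 2016.

[CCF04] M. Charikar, K. Chen, M. Farach-Colton. Finding frequent items in data streams. *Theoretical Computer Science* 312, 2004.

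[CLM+15] M. B. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, A. Sidford. Uniform sampling for matrix approximation. ITCS 2015.

[CLN+22] E. Cohen, X. Lyu, J. Nelson, T. Sarlós, M. Shechner, U. Stemmer. On the robustness of CountSketch to adaptive inputs. ICML 2022.

[CNSS23] E. Cohen, J. Nelson, T. Sarlós, U. Stemmer. Tricking the hashing trick: a tight lower bound on the robustness of CountSketch to adaptive inputs. AAAI 2023.

[CS26] E. Cohen, U. Stemmer. No escape from the quadratic barrier: adaptive attacks on linear $\ell_2$ sketches. arXiv:2610.25008, 2026.

[GLL+26] E. Gribelyuk, H. Lin, X. Lyu, M. Majid, D. P. Woodruff, H. Yu, S. Zhou. Adaptive data analysis and adversarial robustness on insertion-deletion streams. arXiv:2611.08699, 2026.

[Gro75] L. Gross. Logarithmic Sobolev inequalities. *American Journal of Mathematics* 97, 1975.

[HKM+20] A. Hassidim, H. Kaplan, Y. Mansour, Y. Matias, U. Stemmer. Adversarially robust streaming algorithms via differential privacy. NeurIPS 2020.

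[HR10] M. Hardt, G. Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. FOCS 2010.

[HW13] M. Hardt, D. P. Woodruff. How robust are linear sketches to adaptive inputs? STOC 2013.

[PT22] R. Pagh, M. Thorup. Improved utility analysis of Private CountSketch. NeurIPS 2022; arXiv:2205.08397.

[Tal96] M. Talagrand. Transportation cost for Gaussian and other product measures. *Geometric and Functional Analysis* 6, 1996.

[Tro11] J. A. Tropp. Freedman's inequality for matrix martingales. *Electronic Communications in Probability* 16, 2011.

[Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
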